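\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amsfonts}
\usepackage[margin=28mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dM}{\partial_\infty M}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\la}{\langle}
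\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\begin{center}
\Large\textbf{On asymptotically harmonic manifolds \\ of rank one}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\small
\noindent\textbf{Abstract:} We consider asymptotically harmonic manifolds with no
hypothesis on the sign or the size of the curvature, and with no group action. We
prove that they are real analytic, and that a single geodesic of rank one forces the
metric to be Einstein. In odd dimension we classify them: an asymptotically harmonic
manifold with a geodesic of rank one is homothetic to a real hyperbolic space or to a
Damek--Ricci space. The proof first shows that the manifold is harmonic, and then
determines the noncompact simply connected harmonic manifolds. This second step holds
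in every dimension.
\normalsize

\section*{Introduction}

A Riemannian manifold is {\em harmonic} when its volume density in polar coordinates
is a function of the radius. A.~Lichnerowicz asked whether such a space must be flat
or locally symmetric of rank one. The answer is positive up to dimension five
\cite{Besse,Nik}, for compact simply connected manifolds \cite{Szabo}, and for compact
manifolds of negative curvature \cite{BCG}. It is negative in general, because of the
solvable groups of E.~Damek and F.~Ricci \cite{DR}. J.~Heber showed that there are no
further homogeneous examples, and recorded the question whether homogeneity is
automatic \cite{Heber}.

A simply connected manifold without conjugate points is {\em asymptotically harmonic}
when all its horospheres have the same constant mean curvature \cite{Led}. The known
classification results require a compact quotient \cite{FL,BCG,Zimmer}, a homogeneous
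Einstein metric \cite{Heber}, or dimension three \cite{SS,KNP}. In the absence of a
group, P.~Castillon and A.~Sambusetti \cite{CS} described the volume growth, the
spectrum and the measures at infinity when the curvature has a negative upper bound.
They found that the density is equivalent to $\tau(v)e^{hr}$, with $\tau$ constant if
$\nabla R$ is bounded. G.~Knieper and N.~Peyerimhoff \cite{KP} replaced negative
curvature by the existence of a geodesic of {\em rank one}, keeping bounds on $R$ and
$\nabla R$. These works leave open which manifolds actually occur.

We address this question with no curvature hypothesis. In \S2 we show that
asymptotically harmonic manifolds are analytic ({\em Proposition \ref{analytic}}). If
one geodesic has rank one, then $\tau$ is constant ({\em Proposition \ref{uniform}}),
the metric is Einstein, and in odd dimension it is harmonic ({\em Theorem
\ref{density}}). Sections \S3--5 concern noncompact harmonic manifolds of any
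dimension: we construct an analytic boundary at infinity and prove that it is
conformally flat. In \S6 we deduce that these manifolds are Euclidean, real hyperbolic
or Damek--Ricci ({\em Theorem \ref{harmonic}}). Our main result follows: {\em an
odd-dimensional asymptotically harmonic manifold with a geodesic of rank one is
homothetic to a real hyperbolic space or a Damek--Ricci space} ({\em Theorem
\ref{main}}).

This falls short of a classification of all asymptotically harmonic manifolds. In even
dimension we obtain harmonicity only to finite order, and when no geodesic has rank one
we obtain only analyticity.

The first tool is the joint distribution of two Busemann functions. It turns out to be
universal, and leads to a microlocal form of Helgason's inversion formula. The second
tool is a determinant identity along complex null geodesics. It is the functional
equation of a holomorphic isometry from a ball to a Siegel space, a subject developed
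by N.~Mok \cite{Mok}; the case $k=1$ of Proposition \ref{torsion} is close to his
uniqueness problem, treated in \cite{DY}. The idea that a condition on mean curvature
yields regularity of the horospherical foliation goes back to P.~Foulon and
F.~Labourie \cite{FL}.

\section{Notations}

Throughout, $(M,g)$ is a smooth, complete, simply connected manifold of dimension
$n+1\ge3$ without conjugate points. We write $\Delta=\tr\mathrm{Hess}$,
$R_v=R(\cdot,v)v$ and $R'_v=(\nabla_vR)(\cdot,v)v$.

For $v\in SM$, let $\sC,\sA$ be the Jacobi tensors along $\gamma_v$ with
$\sC(0)=\sA'(0)=I$ and $\sC'(0)=\sA(0)=0$. The density is $\theta(v,r)=\det\sA(r)$,
and the metric is $dr^2+g_r$ in polar coordinates. The Hessian at $\gamma_v(0)$ of the
distance to $\gamma_v(r)$ is $\sH(v,r)=\sA(r)^{-1}\sC(r)$. It satisfies
\begin{equation}\label{Hprime}
\partial_r\sH=-(\sA^T\sA)^{-1}=-g_r^{-1},
\end{equation}
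and it decreases to a limit $U(v)$. We shall often use the following fact.

\begin{lem}\label{crossing}
Let $F(s)$ be a smooth curve of real symmetric matrices with $F'(0)$ definite. Then
$\det F$ vanishes at $0$ to order exactly $\dim\ker F(0)$.
\end{lem}
\begin{proof}
The Schur complement on $\ker F(0)$ is $sF'(0)|_{\ker F(0)}+O(s^2)$.
\end{proof}

\subsubsection*{Asymptotically harmonic manifolds}

We say that $M$ is asymptotically harmonic if $\tr U$ is a constant $h$. By Dini's
theorem $\sH\to U$ locally uniformly on $SM$. The Busemann functions are then $C^2$,
with $\mathrm{Hess}\,b=U(-\nabla b)$ and $\Delta b=h$ (cf.\ \cite{Heber}). A solution
of $|\nabla b|=1$, $\Delta b=h$ lies below the Busemann function with the same $1$-jet
at a point, so it equals that function by the maximum principle. The horofunction
boundary $\dM$ is therefore identified with each sphere $S_xM$. We denote by $b_\xi$ a
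Busemann function centred at $\xi$, and by $\nu_x$ the round measure of $S_xM$, viewed
on $\dM$.

Put $D(v)=U(v)+U(-v)$, so that $D\ge0$ and $\tr D=2h$. Along $\gamma_v$ the tensors
$U_\pm=\pm U(\mp\dot\gamma)$ solve the Riccati equation. Hence $D'=-U_+D-DU_-$, and
$\det D$ is constant along geodesics. If $\sJ_\pm'=U_\pm\sJ_\pm$, $\sJ_\pm(0)=I$ and
$y=\sJ_\pm y_0$, then
\begin{equation}\label{growth}
\la Dy,y\ra'=\pm|Dy|^2,\qquad
\sA=\sJ_+\int_0^t(\sJ_+^T\sJ_+)^{-1},\qquad \sA D(v)=\sJ_+-\sJ_-.
\end{equation}
Moreover $\theta(v,r)e^{-hr}=1/\det(\sH(v,r)+U(-v))$ increases to $1/\det D(v)$. The
geodesic $\gamma_v$ has {\em rank one} if $\det D(v)>0$, that is, if
$\theta(v,r)=O(e^{hr})$.

\subsubsection*{Harmonic manifolds and Damek--Ricci spaces}

A complete, simply connected, noncompact harmonic manifold has no conjugate points and
is analytic. By Ledger's formulas \cite{Besse}, the functions
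\begin{equation}\label{ledger}
\tr R_v,\qquad \tr R_v^2,\qquad \tr\,(32R_v^3-9R_v'^2)
\end{equation}
are constant on $SM$, with values determined by $\theta$. We use two further results:
$\theta$ is an exponential polynomial \cite{Nik}, and a homogeneous manifold of this
kind is flat or homothetic to a real hyperbolic or Damek--Ricci space \cite{Heber}.

Let $\cH\oplus\cV$ be a metric Lie algebra whose only bracket is
$\Omega:\Lambda^2\cH\to\cV$, and put
$\omega_Y(X,X')=\la J_YX,X'\ra=\la\Omega(X,X'),Y\ra$. It has {\em Heisenberg type} if
$J_Y^2=-|Y|^2$. We write
$$\dim\cH=2m,\qquad \dim\cV=q=k+1,$$
and we let $U_0$ be the derivation equal to $\frac12$ on $\cH$ and to $1$ on $\cV$. The
Damek--Ricci metric is $dt^2+|e^{tU_0}\cdot|^2$, with density
$2^n\sinh^n\frac r2\cosh^q\frac r2$ and $h=m+q$. For a unit vector $v=s\partial_t+V$
with $V\in\cH$, the operator $R_v$ is $-1$ on the vectors $sY-J_YV$ and $-\frac14$ on
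their complement in $v^\perp$. The space is symmetric exactly when $q=1$, or $q=3$ and
$J_1J_2J_3=\pm I$, or $(m,q)=(4,7)$ \cite{BTV}. The dimensions of Clifford modules give
$k<m+2$, except in the last case.

Finally, a nilpotent metric Lie algebra with bracket $\mathfrak m$ satisfies
$4\la\Ric,E\ra=\la E\cdot\mathfrak m,\mathfrak m\ra$ for symmetric $E$ (cf.\
\cite{Lauret}). Consequently, in an orthonormal frame,
\begin{equation}\label{moment}
\mathfrak m'=E\cdot\mathfrak m\quad\Longrightarrow\quad
\la\Ric',E\ra=\tfrac12|E\cdot\mathfrak m|^2 .
\end{equation}

\section{Asymptotically harmonic manifolds of rank one}

In this section $M$ is asymptotically harmonic.

\subsection{Analyticity}

\begin{prop}\label{analytic}
The metric of $M$ is real analytic. There are a point $o$ and a nonempty connected open
set $\cU\subset S_oM$ such that $b_\xi(y)-b_\xi(o)$ is analytic in
$(y,\xi)\in M\times\cU$.
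\end{prop}
\begin{proof}
Near a given point, choose Busemann functions $b_i$ such that the $db_i^2$ form a basis
of $S^2T^*M$ and the first $n+1$ functions are coordinates. The equations $|db_i|=1$
express $g^{jl}$ rationally in the first derivatives of the $b_i$. In these coordinates
$\Delta b_i=h$ reads
$$\sum g^{jl}(\partial b)\,\partial_j\partial_lb_i+h\sum\partial_jb_i=h.$$
This is an analytic elliptic system. Its smooth solutions are analytic, hence so is $g$.

Next, $U(v)$ is the only symmetric $K$ for which $\det(\sC(t)-\sA(t)K)\equiv e^{-ht}$.
Indeed $\sH(v,t)-K$ is then invertible for all $t>0$ and positive for small $t$. Thus
$K\le U(v)$, while $\tr K=h$. Expanding in $t$, we see that the graph of the continuous
section $U$ is a real analytic set. By Sard's theorem it has a regular point at which
it is transverse to the fibres, so $U$ is analytic on an open subset of $SM$.
Integrating $\mathrm{Hess}\,b=U(-\nabla b)$ shows that $b_\xi(y)-b_\xi(o)$ is analytic
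for $y$ near some point $o$ and $\xi$ near a closed coordinate cube in $S_oM$.

Expand this function in Chebyshev polynomials on the cube. The coefficients of positive
degree are harmonic on $M$ and locally uniformly bounded. They therefore have uniformly
bounded holomorphic extensions near each compact set. They decay exponentially with the
degree near $o$, so the two-constants theorem gives exponential decay near each compact
set. We take for $\cU$ the interior of the cube.
\end{proof}

\subsection{Pairs of Busemann functions}

For a geodesic $\gamma$ from $\xi$ to $\eta$, let $s_\gamma=b_\xi+b_\eta\ge0$, where
both functions vanish at $\gamma(0)$. The function $s_\gamma$ does not increase along
rays towards $\xi$ or $\eta$.

\begin{lem}\label{pair}
If $\gamma$ has rank one, then $s_\gamma$ vanishes only on $\gamma$. The map
$(s_\gamma,b_\eta):M\to\R^2$ is proper, and it sends the volume to a product
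$\mu_\gamma(ds)\,dt$. Two rank one geodesics with a common endpoint have the same
measure $\mu_\gamma$.
\end{lem}
\begin{proof}
Let $B$ be a small disc about $o=\gamma(0)$ in $\{b_\xi=0\}$. On its flow-out
$B\times[0,\infty)$ by $\nabla b_\xi$ we have $D\ge\delta>0$. By (\ref{growth}) the
metric there is $dt^2+g_t$ with $g_t\ge ce^{\delta t}g_0$.

Suppose that $s_\gamma(z)<L$ and $b_\xi(z)=t$. For large $T$, the segment from $z$ to
$\gamma(T)$ is shorter than $T-t+L$. Its point at distance $\sigma$ from $z$ thus has
$b_\xi\ge t+\sigma-L$. Follow the segment back from $\gamma(T)$ and project it to $B$.
If $t\ge L+C$, we find that $z$ lies in the flow-out and that its projection $z_0$
satisfies
\begin{equation}\label{tube}
d_B(z_0,o)\le Ce^{-\delta(t-L)/2}.
\end{equation}
Flowing towards $\eta$ and using (\ref{tube}) gives the first assertion and properness.

Put $s=s_\gamma$ and $f=b_\xi-b_\eta$. Then
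$$\Delta s=2h,\qquad \Delta f=0,\qquad \la\nabla s,\nabla f\ra=0,\qquad
|\nabla s|^2+|\nabla f|^2=4.$$
Let $\mu_0,\mu_1$ be the images of $\vol$ and $|\nabla f|^2\vol$ under $(s,f)$. Apply
the divergence theorem to $\chi(s,f)\nabla f$ and $\chi(s,f)\nabla s$, for test
functions $\chi$. We get $\partial_f\mu_1=0$ and $\partial_s(4\mu_0-\mu_1)=2h\mu_0$.
Hence $(2\partial_s-h)\partial_f\mu_0=0$. Since $\mu_0$ vanishes for $s<0$, it follows
that $\partial_f\mu_0=0$, which is the product structure.

Let $\gamma'$ be a rank one geodesic from $\xi'$ to $\eta$, with
$b_\eta(\gamma'(0))=0$. If $s_\gamma(z)\le L$ and $b_\eta(z)\to-\infty$, then
(\ref{tube}) gives $z\to\eta$ and $b_\xi(z)=d(o,z)+o(1)$. Therefore
$$b_{\xi'}(z)\le d(\gamma'(0),z)=b_\xi(z)+o(1).$$
It follows that $\mu_\gamma[0,L]\le\mu_{\gamma'}[0,L+\varepsilon]$ for all
$\varepsilon>0$. We conclude by symmetry.
\end{proof}

From now on in \S2, we assume that some geodesic has rank one.

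\begin{prop}\label{uniform}
The function $\det D$ is a positive constant $1/\tau$, and $\mu_\gamma=\mu$ does not
depend on $\gamma$. The exponential maps are uniformly bi-Lipschitz on unit balls, and
$M$ is Gromov hyperbolic with boundary $\dM$.
\end{prop}
\begin{proof}
Let $\gamma$ have rank one, and let $\gamma'$ be a nearby geodesic, from $\xi'$ to
$\eta'$. The function $b_\xi+b_{\eta'}$ is $C^2$-close to $s_\gamma$ on $B$, so it has
a nondegenerate minimum there. A rank one geodesic from $\xi$ to $\eta'$ passes through
this minimum, whence $\mu_\gamma=\mu_{\gamma'}$. Since
$\mu_\gamma[0,L]\sim c_nL^{n/2}(\det D)^{-1/2}$ as $L\to0$, the continuous function
$\det D$ is locally constant where it is positive. As $SM$ is connected, the first two
assertions follow.

Now $\delta\le D\le2h$ everywhere, and (\ref{growth}) gives the bi-Lipschitz bound. It
also shows that $|\sA(t)D(v)y|$ is comparable to $|\sJ_+(t)y|$ for $t\ge1$. Geodesics
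from a common point thus diverge uniformly exponentially, and the last assertion
follows from \cite[III.H.1]{BH}.
\end{proof}

Distinct points $\xi,\eta\in\dM$ are therefore joined by a unique geodesic $\gamma$,
and we write $s_{\xi\eta}=s_\gamma$.

\subsection{Measures at infinity}

Fix $x\in M$, normalize the Busemann functions at $x$, and set
$$\phi_z(y)=\int e^{-zb_\eta(y)}\,d\nu_x(\eta),\qquad z\in\C.$$
Then $\Delta\phi_z=z(z-h)\phi_z$, and $\phi_0$ is constant. The first assertion below
extends \cite[Proposition 5.1]{CS}.

\begin{lem}\label{measures}
We have $d\nu_y=e^{-hb_\eta(y)}d\nu_x$. For each $\xi$, the image of $\nu_x$ under
$\eta\mapsto s_{\xi\eta}(x)$ is $\tau^{-1}e^{-hs}\mu(ds)$. Moreover
$\phi_z=\phi_{h-z}$.
\end{lem}
\begin{proof}
Let $\chi$ be a test function of integral one and $r=d(x,\cdot)$. As $T\to\infty$, the
measure $\chi(r-T)e^{-hr}\vol$ tends to $\tau\nu_x$. Since $d(y,\cdot)-r$ has the
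continuous boundary value $b_\eta(y)$, we get the first assertion.

The geodesics from $\xi$ identify $\dM\setminus\{\xi\}$ with any horosphere $H$ centred
at $\xi$. For $y,y'\in H$, put $S(y,y')=s_{\xi\eta}(y)$, where $\eta$ corresponds to
$y'$. The same argument, with $b_\xi$ in place of one of the distance functions, gives
$\tau\,d\nu_y=e^{-hS(y,y')}dy'$.

For $z>0$ consider the bounded function
$\Psi(y)=\tau\int e^{-zs_{\xi\eta}(y)}d\nu_y(\eta)$. We have
\begin{equation}\label{intertwine}
\Psi(y)e^{zb_\xi(y)}=\tau\int e^{-zs_{\xi\eta}(x)}e^{-(h+z)b_\eta(y)}d\nu_x(\eta),
\end{equation}
so $\Delta\Psi+2z\la\nabla b_\xi,\nabla\Psi\ra=0$. By the bi-Lipschitz bound, Moser's
Harnack inequality holds uniformly for this equation. Hence there are arbitrarily large
balls on which $\Psi$ is arbitrarily close to $\sup\Psi$, and likewise for $\inf\Psi$.

On $H$, let $K_L$ be the kernel $e^{-(h+z)S}\mathbf 1_{S\le L}$. Then
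$$\int K_L\,dy'=\Psi(y)+O(e^{-zL}),\qquad
\int K_L\,dy=\int_{[0,L]}e^{-(h+z)s}\mu(ds).$$
By (\ref{tube}), applied with an earlier origin, $K_L$ is supported at bounded
intrinsic distance from the diagonal. By (\ref{growth}), an intrinsic ball of radius
$R$ shrinks into a unit ball after flowing for a time $O(\log R)$ towards $\xi$. Its
volume thus lies between a positive constant and a fixed power of $R$, for large $R$.
About any centre we can therefore find a ball, of uniformly bounded radius, whose
boundary layer has arbitrarily small relative volume. Averaging $K_L$ over such balls
and letting $L\to\infty$ gives
$$\sup\Psi=\inf\Psi=\int e^{-(h+z)s}\mu(ds).$$
The second assertion follows by uniqueness of Laplace transforms. Integrating
(\ref{intertwine}) against $d\nu_x(\xi)$ gives $\phi_{-z}=\phi_{h+z}$, which extends to
all $z\in\C$.
\end{proof}

\subsection{The density function}

\begin{thm}\label{density}
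Let $M^{n+1}$ be asymptotically harmonic, with a geodesic of rank one. At every point
$x$, the function $r^{-n}\theta(v,r)$ is independent of $v\in S_xM$ modulo
$O(r^{n+2})$. In particular $M$ is Einstein. If $n+1$ is odd, then $M$ is harmonic.
\end{thm}
\begin{proof}
By analyticity it suffices to treat a nonempty open set of points $x$. Take $x$ close
to a point of $\cU\subset\dM$. By hyperbolicity, no geodesic through $x$ has both
endpoints outside $\cU$. Identifying $\dM$ with $S_xM$, we have $\cU\cup-\cU=S_xM$, and
hence $\cU\cap-\cU\neq\emptyset$.

For a distribution $f$ supported near $x$, set
$$\hat f(\lambda,\xi)=\int f\,e^{-(h/2+\ii\lambda)b_\xi},\qquad \lambda>0,\ \xi\in\cU.$$
By Lemma \ref{measures}, $\xi\mapsto\nabla b_\xi(y)$ is a local diffeomorphism on
$\cU$. Thus $f\mapsto\hat f$ is an elliptic Fourier integral operator, and
$\hat\delta_x=1$. Let $\chi$ be a real cutoff of small support, equal to $1$ near $0$.
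By stationary phase on a horosphere,
$$c(\lambda)=\int\chi(s)e^{-(h/2+\ii\lambda)s}\mu(ds)$$
is a classical elliptic symbol of order $-n/2$. Choose a real symbol $\varrho$ equal to
$\tau/(2\pi|c|^2)$ for large $\lambda$, and define
$$K=\int_0^\infty\phi_{h/2+\ii\lambda'}\,\varrho(\lambda')\,d\lambda'
   =\int_0^\infty\phi_{h/2-\ii\lambda'}\,\varrho(\lambda')\,d\lambda'.$$
This distribution is real. We claim that $K-\delta_x$ is smooth near $x$.

Let $f$ be $K$ cut off near $x$. The second expression writes $\hat f(\lambda,\xi)$ as
an integral in $(y,\eta,\lambda')$ with phase $\lambda'b_\eta(y)-\lambda b_\xi(y)$.
Integration by parts in $y$, which needs no regularity in $\eta$, restricts it to
$\eta$ near $\xi$ and $\lambda'/\lambda$ near $1$. There the phase is analytic, with
the single nondegenerate critical point $(x,\xi,\lambda)$. So $\hat f$ has an expansion
in powers of $1/\lambda$, with coefficients analytic on $\cU$.

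For $\xi\in\cU\cap-\cU$ we use the first expression instead. The critical point is now
$(x,-\xi,\lambda)$, and we may replace the cutoff by $\chi(s)\chi(s_0)\chi(t)$, where
$$s=s_{\xi\eta}(y),\qquad s_0=s_{\xi\eta}(x),\qquad t=b_\eta(y).$$
Since $b_\xi(y)=s-s_0-t$, Lemmas \ref{pair} and \ref{measures} turn the integral into
$$\tau^{-1}|c(\lambda)|^2\iint\chi(t)e^{\ii(\lambda-\lambda')t}\varrho(\lambda')\,
dt\,d\lambda'=1+O(\lambda^{-\infty}).$$
By analyticity of the coefficients, $\hat f=1+O(\lambda^{-\infty})$ locally uniformly
on $\cU$. The wave front set of $K-\delta_x$ at $x$ therefore misses the covectors
$db_\xi$, $\xi\in\cU$. It is symmetric because $K$ is real, so it is empty. This proves
the claim.

Let $p_t$ be the heat kernel with pole $x$. Local parabolic regularity now gives
\begin{equation}\label{heat}
p_t=\int_0^\infty e^{-t(\lambda^2+h^2/4)}\phi_{h/2+\ii\lambda}\,\varrho(\lambda)\,
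d\lambda+w_t,
\end{equation}
where $w$ is smooth near $x$ up to $t=0$. In normal coordinates we also have
$$p_t\sim(4\pi t)^{-\frac{n+1}2}e^{-r^2/4t}\sum_jt^ju_j,\qquad
u_j(y)=u_0(y)\int_0^1s^{j-1}\frac{\Delta u_{j-1}}{u_0}(sy)\,ds,$$
with $u_0=(r^{-n}\theta)^{-1/2}$. Let $P$ be a homogeneous Euclidean harmonic
polynomial of degree $d\ge1$, and apply $P(\partial)$ to (\ref{heat}) at the origin.
This functional kills multiples of $r^2$, so the left side is $O(t^{-(n+1)/2})$. On the
right side, $P(\partial)\phi_z(0)$ is a polynomial in $z$, which must then be constant.
It vanishes at $z=0$, so it is zero. Hence $P(\partial)p_t(0)$ is smooth in $t$, and
\begin{equation}\label{parity}
P(\partial)u_j(0)=0\quad\mbox{unless $j-\frac{n+1}2$ is a nonnegative integer.}
\end{equation}

Suppose that the first nonradial term of $u_0$ has degree $l$ and a nonzero component
$r^{2j}P$, where $l=2j+d$. By the recursion, $u_i$ is radial below degree $l-2i$ for
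$i\le j$. Its nonradial part in that degree is obtained from that of $u_0$ by applying
the Euclidean Laplacian $i$ times and dividing by $(l-1)\cdots(l-i)$. Thus
$P(\partial)u_j(0)\ne0$. By (\ref{parity}), $n+1$ is even and $l\ge n+2$. The term of
degree two, together with Schur's lemma, gives the Einstein condition.
\end{proof}

\begin{rem}
In even dimension the smooth term $w$ can absorb the coefficients with
$j\ge\frac{n+1}2$. This is the only place where parity is used.
\end{rem}

\section{Harmonic manifolds near infinity}

In \S3--5, $M$ is harmonic, of any dimension, and its curvature is not constant.

\subsection{An analytic boundary}

\begin{lem}\label{normal}
Let $f_j$ be semialgebraic functions of bounded complexity on a ball. After passing to
a subsequence and to a smaller ball with centre $x_0$, either $f_j=0$, or
$f_j/f_j(x_0)$ converges smoothly to a nowhere vanishing function.
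\end{lem}
\begin{proof}
Choose square-free equations $P_j(x,f_j)=0$ of bounded degree. Multiply together the
discriminant of $P_j$, its extreme nonzero coefficients, and a nonzero polynomial of
bounded degree vanishing at the discontinuities of $f_j$. After normalization and
extraction, these products have no zeros on a fixed complex ball. There $f_j$ is
holomorphic, and it is either zero or nowhere zero. On each complex line it is constant
or takes each value a bounded number of times. Montel's criterion and Hurwitz's theorem
give the conclusion.
\end{proof}

\begin{prop}\label{boundary}
After scaling, $\theta=2^n\sinh^n\frac r2\cosh^q\frac r2$ with $n=2m+q$. Over some open
set $\cU\subset S_oM$, with $t=r$ and $a=e^{-t}$, we have
\begin{equation}\label{form}
g^{-1}=\partial_t^2+aG,\qquad G=G_0+aG_1+a^2G_2+\cdots,
\end{equation}
where $G$ is analytic across $a=0$. The form $G_0\ge0$ has rank $2m$, and $G_1$ is
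positive on $\ker G_0$. With these metrics, the bracket of $\cH=\mathrm{Im}\,G_0$
modulo $\cH$ has Heisenberg type.
\end{prop}
\begin{proof}
By Lemma \ref{crossing} and (\ref{Hprime}), $\sH(v,r)$ is the only symmetric $K$ such
that
$$\det(\sC(t)-\sA(t)K)=\theta(r-t)/\theta(r)\quad\mbox{for all }t.$$
The Taylor coefficients of the left side are polynomials in $(v,K)$. The right side
ranges in a finite-dimensional space, since $\theta$ is an exponential polynomial. Thus
$\sH$ is a semialgebraic function of $v\in S_oM$ and of $\theta(r-\cdot)/\theta(r)$.
Polynomial relations of bounded degree pass to limits of difference quotients. So, as
functions of $v$, the metric $g_r$ and the shape operator $U_r$ of the sphere have
complexity bounded independently of $r$.

{\em A homogeneous limit.} We have $\tr U_r\to h\ge0$ and
$\tr g_r^{-1}=-(\log\theta)''$. Choose $r_j\to\infty$ with $g_{r_j}^{-1}\to0$, and a
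semialgebraic $g_{r_j}$-orthonormal frame $e_i=\epsilon_iX_i$, where the $X_i$ are
round-orthonormal. Inside any given ball, apply Lemma \ref{normal} to the $\epsilon_i$,
to the components of $X_i$ and $U_{r_j}$, and to the structure functions
$$c_{ii'}^l=O(\epsilon_i\epsilon_{i'}/\epsilon_l)+o(1).$$
Their logarithmic derivatives along the $e_i$ tend to zero. Divided by
$\max(1,|c(x_0)|)$, the $c_{ii'}^l$ subconverge to a Lie bracket $\mathfrak m$. A
coefficient survives only if $\epsilon_l=o(\epsilon_i)$ and
$\epsilon_l=o(\epsilon_{i'})$, so $\mathfrak m$ is nilpotent. Its scalar curvature is
$-\frac14|\mathfrak m|^2$, while that of the spheres is bounded. Hence $c$ is bounded.

By (\ref{ledger}) and the Einstein equation, $M$ has bounded geometry. A pointed limit
at $\exp(r_jx_0)$ is a harmonic manifold with the same density, and $r-r_j$ tends to a
function $b$ with $|\nabla b|=1$ and $\Delta b=h$. Locally, the level $b=0$ is a
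nilpotent group with left-invariant fundamental forms. By analytic uniqueness for the
Einstein equation, the metric is locally $dt^2+g_t$ with $g_t$ left-invariant. The
shape operator $U_t$ has constant trace and norm, and $U_t'+hU_t-\Ric_t$ is a constant
multiple of $I$. Therefore $\la\Ric_t,U_t\ra$ is constant. By (\ref{moment}), its
derivative is $\frac12|U_t\cdot\mathfrak m|^2+|U_t'|^2$, so $U_t$ is a constant
symmetric derivation.

By analyticity the limit is the corresponding solvable group. It cannot have constant
curvature, since by (\ref{ledger}) the same would hold for $M$. By Heber's theorem it
is a Damek--Ricci space after scaling. Isometric completely solvable groups are
isometrically isomorphic \cite{Alek}. Hence $\mathfrak m$ has Heisenberg type,
$U_t=U_0$, and $\theta$ is as stated.

{\em The expansion.} Now $\sH$ is semialgebraic in $(v,a)$. On a small ball $\cU$ it
has a convergent Puiseux expansion in $a$. The previous step, applied to arbitrarily
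small balls, identifies the limits of the eigenvalues of $U_r$ and of $|U_r'|$. Thus
$U_r=U_0+O(a^\delta)$ in a parallel frame. By Levinson's theorem,
$\sA=(I+o(1))e^{tU_0}$ in suitable bases. Consequently $G=\partial_a\sH$ has the form
$E(I+o(1))E$, with $E=\mathrm{diag}(I_{2m},a^{1/2}I_q)$.

Let $P(a)=\int_0^aG$. The identity that characterizes $\sH$ gives
\begin{equation}\label{detP}
\det(P(a)-P(a'))=f(a)f(a')(a-a')^n(a+a')^q,
\end{equation}
where $f$ is analytic and $f(0)\ne0$. Let $\tilde P$ be the continuation of $P$ once
around $a=0$. The identity persists for all pairs of branches. So, for small $a>0$, the
function $\det\mathrm{Im}\,\tilde P(a+\ii y)$ vanishes to order $n$ at $y=0$. Since
$\re\tilde P'(a)>0$, Lemma \ref{crossing} shows that $\tilde P(a)$ is real. Applied to
$\tilde P(a)-P(a')$, the same lemma gives $\tilde P=P$. Hence $G$ is analytic in $a$.

Finally, the argument for the homogeneous limit applies at each point of $\cU$, with an
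adapted frame rescaled by $a^{1/2}$ and $a$. It gives the last assertion.
\end{proof}

We shrink $\cU$ freely. The {\em model} is the Damek--Ricci space of this bracket, and
$R_0$ is its curvature. There is a unique complement $\cV$ of $\cH$ such that
$G_1=g_\cV^{-1}+B$ with $B\in S^2\cH$. The letters $X,V$ denote horizontal vectors, and
$Y,W$ vertical ones.

Given an analytic function $\varphi$ on $\cU$, the Cauchy--Kovalevskaya theorem solves
$|\nabla\log\hat a|=1$ with $\hat a/a\to e^{2\varphi}$. This gives another {\em gauge}
of the form (\ref{form}). If $\nabla\varphi$ is the horizontal gradient, a first-order
expansion gives
\begin{equation}\label{gauge}
\hat G_0=e^{-2\varphi}G_0,\qquad
e^{4\varphi}\hat G_1=G_1+2\mathcal L_{\nabla\varphi}G_0
+4\nabla\varphi\otimes\nabla\varphi-2|\nabla\varphi|^2G_0.
\end{equation}
Thus $\hat\cV=\{Y+2J_Y\nabla\varphi\}$. At a given point we can prescribe $d\varphi$,
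and use the symmetric horizontal Hessian of $\varphi$ to make $B$ vanish.

\begin{lem}\label{eigen}
In every gauge, $G_2$ vanishes on $\ker G_0$. Along the geodesics ending in $\cU$, the
$q$ lowest eigenvalues of $R_v$ are $-1+O(a^4)$, locally uniformly for bounded momentum
in $T^*\cU$.
\end{lem}
\begin{proof}
Each such geodesic is a $t$-line in some gauge, where (\ref{detP}) holds again. Write
$P$ in blocks along $\cH\oplus\cV$. The vertical Schur complement of $P(a)-P(a')$ has
definite derivative at $a'=-a$. It vanishes there by Lemma \ref{crossing}. Since
$P_{\cH\cV}=O(a^3)$, the block $P_{\cV\cV}$ has no term in $a^3$.

A change of Lagrangian Jacobi tensor replaces $P$ by $P(I+CP)^{-1}$, with $C$ constant
and symmetric. Choose $C$ to remove the terms in $a^2$, $a^3$, $a^4$ from
$P_{\cH\cH}$, $P_{\cH\cV}$, $P_{\cV\cV}$ respectively. The same vanishing then removes
the term in $a^5$ from $P_{\cV\cV}$. The new Jacobi tensor has Gram matrix
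$e^{tU_0}(I+F)e^{tU_0}$, where the three blocks of $F$ are $O(a^2)$, $O(a^{5/2})$ and
$O(a^4)$. The blocks of $R_v+U_0^2$ have the same orders, which gives the estimate. The
construction depends analytically on the momentum.
\end{proof}

\subsection{Curvature and torsion at infinity}

Let $\nabla$ be the metric connection on $\cU$ that preserves $\cH$ and $\cV$ and has
torsion
$$T(X,X')=-\Omega(X,X'),\qquad T(Y,X)=\sT_YX-S_XY,\qquad T(Y,W)\in\cH,$$
with $\sT_Y$ and $S_X$ symmetric (cf.\ \cite{Hladky}). Put
$$N_Y(X;X',X'')=\la(\nabla_XJ)_YX',X''\ra,\qquad \sM_{YW}=(\nabla_YJ)_W.$$
Over a point where $B=0$, Lemma \ref{eigen} shows that the curvature of $g$ agrees with
that of $dt^2+a^{-1}g_\cH+a^{-2}g_\cV$ modulo $O(a^{3/2})$. To this order, in the
rescaled orthonormal frame, the Koszul, Gauss and Codazzi formulas give
$R_{\partial_t}=-U_0^2$ and
\begin{equation}\label{curv}
\begin{aligned}
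R(X,Y)\partial_t&=-\tfrac14J_YX+\tfrac12a^{1/2}S_XY+\tfrac12a\,\sT_YX,\\
\la R(X,Y)X',X''\ra&=-\tfrac12a^{1/2}N_Y(X;X',X''),\\
R(X,Y)W&=-\tfrac14J_YJ_WX-\tfrac12\la Y,W\ra X
+\tfrac12a(\sM_{YW}+J_Y\sT_W+J_W\sT_Y)X.
\end{aligned}
\end{equation}
The last two lines assume $S\equiv0$. In that case, the horizontal part of $R-R_0$ is
$aR^\nabla$ plus $a$ times products $\omega_W\otimes\sT_W$, and the components not
determined by these are those of $R_0$. If $B\ne0$, the formulas hold modulo $O(a)$.

\begin{lem}\label{holo}
In every gauge $S=0$. Over a point where $N=B=0$, we have
$R=R_0+a\dot R+O(a^{3/2})$ with $\dot R(J_YV,V,V,J_YV)=0$.
\end{lem}
\begin{proof}
Let $v=s\partial_t+V$ be a unit vector near $\partial_t$. The lower spectral block of
$R_v+I$ is analytic in $(a^{1/2},V)$. Bounded momentum means $V=O(a^{1/2})$, so this
block vanishes to order $8$ at the origin by Lemma \ref{eigen}. Suppose that
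$R=R_0+a^{j/2}\dot R+\cdots$ with $j\le2$. The coefficient of $a^{j/2}$ in the block is
$\dot R(sY-J_YV,v,v,sY-J_YV)$. This is a homogeneous quartic in $(s,V)$ vanishing to
order $6$ in $V$, so it is zero. For $j=1$ its term linear in $V$ gives $S=0$. For
$j=2$ we put $s=0$.
\end{proof}

The first Bianchi identity now says that the cyclic sum of $N_Y$ vanishes and that
\begin{equation}\label{vertical}
\la R^\nabla(X,X')Y,W\ra=-\la(\sM_{YW}+J_W\sT_Y+\sT_YJ_W)X,X'\ra.
\end{equation}
Taking $W=Y$, and separating the parts that commute and anticommute with $J_Y$, we get
$\sM_{YY}=0$ and $J_Y\sT_Y=-\sT_YJ_Y$.

Let $Y$ be a unit vector, and complete it to an orthonormal basis by $W_1,\dots,W_k$.
Since $(\nabla_XJ)_Y$ anticommutes with $J_Y$, the cyclic identity shows that $N_Y$ has
type $(3,0)+(0,3)$ for $J_Y$. Let $\Omega_i$ be the $(2,0)$ part of $\omega_{W_i}$, and
also its matrix in a unitary basis $(e_b)$ of $\cH^{1,0}$. These matrices are skew, and
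$\Omega_i^*\Omega_j+\Omega_j^*\Omega_i=2\delta_{ij}I$. Define
\begin{multline*}
\cT_Y(X_0,X_1,X_2,X_3)=\sum_i\bigl[2\Omega_i(X_0,X_1)\Omega_i(X_2,X_3)\\
-\Omega_i(X_1,X_2)\Omega_i(X_0,X_3)-\Omega_i(X_3,X_1)\Omega_i(X_0,X_2)\bigr].
\end{multline*}
By (\ref{gauge}) and the Koszul formula, at a point where $\varphi=0$, a change of
gauge adds $2\ii\cT_Y(\nabla\varphi,\cdot,\cdot,\cdot)$ to $N_Y^{3,0}$. The Clifford
relations give
\begin{equation}\label{Gamma}
\sum_{b,c}\cT_Y(X,X',e_b,e_c)\,\overline{\Omega_i(e_b,e_c)}=2\Omega_i(\Gamma X,X').
\end{equation}
Here $\Gamma=m+2-k$ if $q\ne3$. If $q=3$, then $\Gamma$ acts on each eigenspace of
$J_1J_2J_3$ as the dimension of the other one. Thus $\Gamma>0$ when the model is not
symmetric. We call $N$ {\em trace-free} if, for all $Y$, the contractions of $N_Y$ with
the $\bar\Omega_i$ in the last two arguments vanish. By the cyclic identity, the other
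contractions then vanish too.

\begin{lem}\label{ell}
If the model is not symmetric, there is a unique horizontal field $\ell$ such that
$N_Y^{3,0}-2\ii\cT_Y(\ell,\cdot,\cdot,\cdot)$ is trace-free. A change of gauge adds
$d\varphi|_\cH$ to the dual covector of $\ell$.
\end{lem}
\begin{proof}
Clifford modules are rigid, so $(\nabla_XJ)_Y=[F_X,J_Y]$ with $F_X$ skew. Define
$\alpha_W\in\cH$ by $\la\alpha_W,X\ra=2\la F_X,J_W\ra$. For orthonormal $Y,W$, the type
of $N_Y$ gives $\la(\nabla_XJ)_Y,J_W\ra=\la\alpha_W,J_YX\ra$. The left side is skew in
$Y,W$. Hence $J_W\alpha_W=J_Y\alpha_Y$, so $\alpha_W=J_W\alpha$ for a single vector
$\alpha$. By (\ref{Gamma}), the required field is $\ell=\frac14\Gamma^{-1}\alpha$.
\end{proof}

\section{Null geodesics at infinity}

We complexify (\ref{form}) near $a=0$. Write a covector as $A\,da/a+(V,\eta)$, with
$V\in\cH$ and $\eta\in\cV$. Let $\alpha$ be the Liouville form, $\pi$ the projection to
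the base, and $E=A^2+aG$ the squared norm. The Hamiltonian field of $E/2$ is
$a\mathcal X$, where $\mathcal X$ is analytic. It vanishes on the symplectic manifold
$\cZ=\{a=A=V=0,\ \eta\ne0\}$. Since $S=0$, its linearization there is
$$\dot a=A,\qquad \dot A=-|\eta|^2a,\qquad \nabla V=J_\eta V,\qquad \nabla\eta=0,\qquad
\dot x=V+a\eta.$$
We work near a real point $(x_0,Y)$ of $\cZ$, with $|Y|=1$. By analytic continuation,
the Jacobi determinant along any non-null complex geodesic in $\{a\ne0\}$ is $\theta$
of the complex length.

\subsection{A family of Lagrangian subspaces}

\begin{lem}\label{periodic}
Near $(x_0,Y)$ the flow of $\mathcal X$ is periodic, with a holomorphic period equal to
$2\pi/|\eta|$ on $\cZ$.
\end{lem}
\begin{proof}
Consider real initial data with $a>0$ small and $|A|+|V|<\delta a$. In one period of
the linearized flow, the orbit crosses $a=0$ twice, transversally. If $\sigma$ is the
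time of $\mathcal X$, the length element $\sqrt E\,d\sigma/a$ has residues $1$ and $-1$
at these crossings. Pass above both in the $\sigma$-plane. Then the length returns to
$0$ at a real time close to $2\pi/|\eta|$.

The resulting return map is homogeneous and canonical, and it preserves $E$. The Jacobi
determinant vanishes to order $n$ at the endpoint, where the metric is Riemannian. By
Lemma \ref{crossing}, the return map sends vertical spaces to vertical spaces. It is
therefore the lift of a local isometry $\psi$.

The construction is analytic in $(a,A/a,V/a,x,\eta)$ up to $a=0$, and it gives
$\psi=\mathrm{id}+O(a^2)$. Uniqueness of the gauge with $\varphi=0$ forces
$\psi=\mathrm{id}$. Thus an open set of orbits is closed.

Blow up $\cZ$. Locally, an eigencoordinate of the linearization defines the exceptional
divisor. By the implicit function theorem it returns to its value at a unique
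holomorphic time near $2\pi/|\eta|$. By analytic continuation along the connected
exceptional fibre, these times are periods and agree with one another. They descend to
a holomorphic function.
\end{proof}

After a change of time the flow is a circle action, which we linearize by averaging. We
obtain coordinates $(\zeta,\bx,\bar\by)\in\cZ\times\C^{m+1}\times\C^{m+1}$, with weights
$0,1,-1$. The first components $w,\bar w$ of $\bx,\bar\by$ are chosen so that
$$a=w+\bar w+O(2),\qquad A=\ii|\eta|(w-\bar w)+O(2).$$
Let $\cC=\{\bar\by=0\}$, with its projection $\pr:\cC\to\cZ$, and let $\cA$ be the
fibre over $(x_0,Y)$.

On $\cC$ we have $E=0$, so $a$ divides $A^2$ and $\varpi=A/a$ is holomorphic. The form
$\alpha|_\cC$ is then holomorphic and invariant, hence pulled back from $\cZ$. Thus
$\cC$ is coisotropic in the ordinary cotangent bundle, with reduction $\cZ$. The fibres
of the submersion $\pi|_\cC$ project to conic Lagrangians of $\cZ$. For $\bx\in\cA$,
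the tangent space of the one through $\bx$, taken modulo the Euler field $\mathcal E$,
is a Lagrangian subspace $\Lambda(\bx)$ of the fixed symplectic space
$$\ker\alpha/\mathcal E=(T^*\R^k\oplus\cH)\otimes\C.$$

\begin{lem}\label{jet}
We have $\Lambda(0)=\C^k\oplus\cH^{1,0}$. There are coordinates $(w,V)\in\C\times\C^m$
on $\cA$ in which $\Lambda(\bx)$ is the graph of a symmetric matrix
$\left(\begin{smallmatrix}\lambda&\beta^T\\ \beta&Z\end{smallmatrix}\right)$ with
$$\lambda=wI,\qquad \beta_i=\Omega_iV,\qquad Z=z(V)+wQ\qquad\mbox{modulo }O(2).$$
Here $z(V)(u,u)$ is a nonzero multiple of $N_Y(u;u,V)$. If $B(x_0)=0$, then $Q$ is a
nonzero multiple of $\sT_Y^{2,0}$.
\end{lem}
\begin{proof}
On $\cC\cap\{a=0\}$ the equations of motion are
$$\dot x=V,\quad \nabla V=J_\eta V,\quad \la\nabla\eta,W\ra=\la\sT_WV,V\ra,\quad
\dot\varpi=-\tfrac12\bigl(\varpi^2+|\eta|^2+B(V,V)\bigr).$$
Over $x_0$, write $\eta=Y+W$ with $W\perp Y$, and $u=V^{1,0}$. Invariance of $\cC$
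gives, to second order,
$$\varpi=\ii+\tfrac\ii2\la W,W\ra-\tfrac13\sT_Y(u,u)+\tfrac\ii6B(u,u),\qquad
V^{0,1}=-\tfrac\ii2J_Wu+\tfrac16(\nabla_uJ)_Yu.$$
The differential of $\pr$ sends $(W,u)$ to $(W,\ii u)$, which gives $\Lambda(0)$.

A vector tangent to $\cA$ is the Hamiltonian vector of a function vanishing on $\cC$.
The velocity of $\Lambda$ along it is the fibre Hessian of this function. Up to sign,
this is the second fundamental form just computed, paired with the projected vector.
These projections are spanned by $\partial_a-\ii Y$ and $\cH^{1,0}$. Rescaling $w$ and
$V$ gives the statement.
\end{proof}

We scale the symplectic form by a constant so that the determinant of the pairing
between $\Lambda(\bx)$ and $\overline{\Lambda(\by)}$ is
$\cD(\bx,\bar\by)=\det\Sigma\,\det(I-Z\bar Z)$, where
\begin{equation}\label{Sigma}
\Sigma=\lambda+\bar\lambda+\begin{pmatrix}\beta^T&\bar\beta^T\end{pmatrix}
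\begin{pmatrix}-Z&I\\ I&-\bar Z\end{pmatrix}^{-1}
\begin{pmatrix}\beta\\ \bar\beta\end{pmatrix}.
\end{equation}
Barred quantities are evaluated at $\by$. The {\em rank} of a function of
$(\bx,\bar\by)$ is the dimension of the span of the functions obtained by fixing $\by$.

\subsection{The determinant identity}

\begin{lem}\label{isometry}
If $k=0$, then $\cD=1$. If $k\ge1$, then $\cD=\rho^k$, where $\rho=w+\bar w+O(2)$ is
holomorphic in $(\bx,\bar\by)$ and has rank at most $m+2$.
\end{lem}
\begin{proof}
Take $\bx,\bar\by$ small, in narrow cones about the positive axes of $w$ and $\bar w$,
in the linearizing coordinates. Fix the base point $y_0$ of $\bar\by\in\bar\cA$, and set
$$\mathcal L=\{(\zeta,\bx,\bar\by,\varepsilon):\pi(\zeta,\varepsilon\bx,\bar\by)=y_0\}.$$
This manifold has dimension $n+2$, and we immerse it by
$(\zeta,\bx,\varepsilon\bar\by)$. For $\varepsilon\ne0$ its image consists of geodesics
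issuing from $y_0$. For $\varepsilon=0$ it is the inverse image under $\pr$ of the
Lagrangian whose tangent space gives $\overline{\Lambda(\by)}$.

On $\mathcal L$ we have $E=4|\eta|^2w\bar w\varepsilon+O(\varepsilon^2)$. Parametrize
the orbit by $(\zeta,\sqrt\varepsilon s\bx,\sqrt\varepsilon s^{-1}\bar\by)$. As
$\varepsilon\downarrow0$, dominated convergence shows that the length $t$ from $y_0$
tends to
$$\pm2\ii\sqrt{w\bar w}\int_0^\infty\frac{ds}{ws^2+\bar w}=\pm\ii\pi.$$
By the Gauss lemma $\alpha=\sqrt E\,dt$. Also $\alpha$ restricts to zero on
$\{\varepsilon=0\}$, so $\alpha=\alpha_0\,dE+E\alpha_1$ with $\alpha_0,\alpha_1$
holomorphic. Hence $t=\pm\ii\pi+\sqrt E\,\varsigma$, with $\varsigma$ holomorphic on
$\mathcal L$. Moreover $a\mathcal X\varsigma=1$ and $\mathcal E\varsigma=-\varsigma$.

The normal Jacobi fields vanishing at $y_0$ form the bundle
$\ker dE\cap\ker d\varsigma$, which extends across $\varepsilon=0$. Their determinant
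has logarithmic derivative $\sqrt E\,\theta'(t)/\theta(t)$, which tends to
$q/\varsigma$. On $\{\varepsilon=0\}$ the bundle contains
$\mathcal E+\varsigma a\mathcal X$, whose value as a Jacobi field is
$\varsigma\dot\gamma$. Replace this field by $\dot\gamma$. We obtain a basis of
$\pr^{-1}\overline{\Lambda(\by)}$ modulo $\mathcal E$, whose determinant in
$\dot\gamma^\perp$ is a constant times $\varsigma^k$.

In $\ker\alpha|_{T\cC}/\mathcal E$, the map $d\pi$ has kernel $\Lambda(\bx)$ and image
$\dot\gamma^\perp$, while $d\pr$ has kernel $T\cA$. So this determinant equals
$\cD(\bx,\bar\by)$, up to a constant and a nonvanishing factor independent of $\by$. On
each radial line of $\cA$ in our cone we have proved
\begin{equation}\label{line}
\cD(\bx,\bar\by)=f(\bx)\,c(\by)\,\bigl(\varsigma_0(\bx)+c'(\by)\bigr)^k,
\end{equation}
where $\varsigma_0$ is an affine parameter and $f\neq0$. The identity continues along
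the punctured disc of that line.

If $k=0$, we conclude using $\cD(\bx,0)=\cD(0,\bar\by)=1$. Let $k\ge1$. By Lemma
\ref{jet}, $\cD=(w+\bar w)^k+\cdots$. By (\ref{line}), its zero divisor has a component
of multiplicity $k$ through the origin. Thus $\cD=\rho^k$. On each of our lines, the
functions $\rho(\cdot,\bar\by)$ span a plane, which contains functions of order $0$ and
$1$ at the origin. A linear combination of them with zero $1$-jet at the origin
therefore vanishes on all these lines, hence identically.
\end{proof}

\subsection{Vanishing of the torsion}

\begin{prop}\label{torsion}
If the model is symmetric and $q\le3$, then $N=0$. If it is not symmetric and
$\ell=B=0$ at $x_0$, then $N=\sT=0$ at $x_0$.
\end{prop}
\begin{proof}
If $z=0$, then $N_Y^{3,0}$ is totally skew with zero cyclic sum, so $N_Y=0$. It
therefore suffices to prove $z=0$, and also $Q=0$ in the nonsymmetric case. The cyclic
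sum of $z$ vanishes, and in the nonsymmetric case so do its contractions with the
$\bar\Omega_i$. In this proof, brackets denote Hermitian products. If $k=0$, then
$\det(I-Z\bar Z)=1$, and so $Z=0$.

\medskip
{\em The case $k\ge2$.} By Lemma \ref{crossing}, $\Sigma$ vanishes on the real
hypersurface $\rho(\bx,\bar\bx)=0$. Thus $\Sigma=\rho\Sigma_1$, where the linear part
of $\Sigma_1$ is traceless. The mixed quadratic part of $\Sigma$ is $2|V|^2I$. Taking
traces, we see that the mixed quadratic part of $\rho$ is $2|V|^2$, and then that
$\Sigma_1$ has no term linear in $V$. Since $\rho$ has rank $m+2$, a change of
coordinates tangent to the identity turns it into $|f_0|^2(w+\bar w+2|V|^2)$, with
$f_0=1+O(2)$ holomorphic. Absorbing $|f_0|^2$, we get
\begin{equation}\label{ball}
\Sigma=(w+\bar w+2|V|^2)\Sigma_1,\qquad \det\Sigma_1\det(I-Z\bar Z)=|f_0|^{2k}.
\end{equation}
Give $V$ weight one and $w$ weight two. Up to weight two,
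$\Sigma_1=I+\sigma+\bar\sigma+\kappa(V)$. Here $\sigma=w\sigma^0+\sigma^1(V)$ is
holomorphic and the $\kappa_{ij}$ are Hermitian forms. The second equation gives
\begin{equation}\label{trk}
\sum_i\kappa_{ii}(V)=|z(V)|^2.
\end{equation}

Fix $i\ne j$. Put $\beta_\pm=(\beta_i\pm\ii\beta_j)/\sqrt2$, with linear part
$\Omega_\pm V$ and part $\beta'_\pm$ quadratic in $V$. Let $E_\pm$ be the eigenspaces of
$I_{ij}=\Omega_i^*\Omega_j$, of dimensions $d_\pm$, labelled so that $\Omega_\pm$ kills
$E_\mp$. The images of $\Omega_+$ and $\Omega_-$ are orthogonal, and
$\tilde V=\overline{\Omega_iV}$ belongs to $E_\pm$ when $V$ does. For $V\in E_+$ and any
$V'$, the terms of bidegree $(2,1)$ in (\ref{ball}) give
\begin{gather*}
2\la\beta'_+,\Omega_-V'\ra+\la(\Omega_+V)^{\otimes2},z(V')\ra=0,\qquad
\la\beta'_-,\Omega_+V'\ra=0,\\
\la\beta'_+,\Omega_+V'\ra+\la\beta'_-,\Omega_-V'\ra=0.
\end{gather*}
Hence $z$ vanishes on $E_+^3$, and likewise on $E_-^3$. This settles the symmetric
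case, where one of $E_\pm$ is zero. Moreover $\beta'_-=0$, and the cyclic identity
gives $|\beta'_+|^2=2|z(\tilde V)\tilde V|^2$. The terms of bidegree $(2,2)$ in
$\Sigma_{ii}+\Sigma_{jj}$ now give, on $E_+$,
\begin{equation}\label{22}
|V|^2(\kappa_{ii}+\kappa_{jj})(V)=2|z(\tilde V)\tilde V|^2+2|z(V)\tilde V|^2.
\end{equation}

On $E_+\times E_+\times E_-$, split $z$ into parts $z^s,z^a$, symmetric and skew in the
first two arguments. By the cyclic identity, the components of $z$ with two arguments
in $E_+$ have squared norm $n_+=6|z^s|^2+2|z^a|^2$. Since $z$ is trace-free, the means
of the two squares in (\ref{22}) over the unit sphere of $E_+$ are
$$\frac{2|z^s|^2}{d_+(d_++1)}\qquad\mbox{and}\qquad\frac{|z^s|^2+|z^a|^2}{d_+(d_++1)}.$$
Adding the corresponding formula on $E_-$, we get
$$\tr(\kappa_{ii}+\kappa_{jj})=\frac{n_+}{d_++1}+\frac{n_-}{d_-+1},\qquad
n_++n_-=|z|^2.$$
For $k=2$, this and (\ref{trk}) force $z=0$. For $k\ge3$ we have $d_\pm=m/2$. Summing
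over pairs gives $|z|^2=\frac k{m+2}|z|^2$, so again $z=0$.

We turn to $Q$. Now $\beta_i=\Omega_i(V+w\gamma_iV+b_i(V))$ up to weight three, with
$b_i$ cubic, and $Z=wQ+Z_2(V)$ up to weight two. The term $w\bar w$ of (\ref{ball})
shows that $\sigma^0$ is imaginary, so we may take it diagonal. The terms $V^2\bar w$,
$V^3\bar V$ and $wV\bar V$ give
\begin{gather*}
\sigma^1_{ij}=(\Omega_iV)^T\bar Q\,\Omega_jV,\qquad
I_{ji}b_i+I_{ij}b_j=2\sigma^1_{ij}V,\\
I_{ji}\gamma_i+I_{ij}\gamma_j=\kappa_{ij}+2\sigma^0_{ij}.
\end{gather*}
Thus $b_i=\sigma^1_{ii}V$ and $\gamma_i=\frac12\kappa_{ii}+\sigma^0_{ii}$. For $i\ne j$
the matrix $I_{ij}$ is not scalar, so $\sigma^1$ is a scalar matrix. Also
$\kappa_{ii}-\kappa_{jj}$ anticommutes with $I_{ij}$, and by (\ref{22}) so does
$\kappa_{ii}+\kappa_{jj}$.

We claim that each $\kappa_{ii}$ vanishes. If $k\ge3$ and $i,j,l$ are distinct, then
$I_{jl}$ commutes with $\kappa_{ii}$ and anticommutes with $\kappa_{jj}$. The
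$\kappa_{ii}$ are thus mutually orthogonal, and their sum is zero. If $k=2$, the term
$V^3\bar V^3$ of the trace of (\ref{ball}) gives
$$\sum_i|Z_2\,\overline{\Omega_iV}|^2=|V|^2\bigl(|Z_2|^2+\tfrac12\tr\kappa(V)^2\bigr).$$
When the components of $V$ in $E_\pm$ have equal length, the $\Omega_iV$ are
orthogonal, so $\kappa(V)=0$. As $\kappa_{ii}$ exchanges $E_+$ and $E_-$, the claim
follows.

The term $wV\bar w\bar V$ of the trace now reduces to
$\sum_i|Q\,\overline{\Omega_iV}|^2=|V|^2|Q|^2$. Hence $(m-k)|Q|^2=0$. If $Q\ne0$,
choose $V$ with $\sigma^1(V)\ne0$. The $k$ vectors $\Omega_iV$ are then independent,
and they lie in the hyperplane annihilating $V$. So $k<m$, a contradiction.

\medskip
{\em The case $k=1$.} Use $(\lambda,\beta)$ as coordinates, and write
$Z=c(\beta)+\lambda Q+O(2)$. Put $P=\beta\beta^T-\lambda Z$, and normalize
$|\beta\wedge Z|^2=|\beta|^2|Z|^2-|Z\bar\beta|^2$. Up to bidegree $(2,2)$,
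$$\cD=\lambda+\bar\lambda+2|\beta|^2+2\re\la P,Z\ra-2|\beta\wedge Z|^2.$$
View $\cD$ as a Hermitian form on differential operators at the origin. It is
nondegenerate on those of order at most one. By the rank bound, it vanishes on their
orthogonal complement. For a homogeneous second-order operator $\partial$, this says
\begin{equation}\label{gauss}
\re\la\partial Z,\partial P\ra=|\partial(\beta\wedge Z)|^2+\tfrac14|c^*\partial P|^2.
\end{equation}
If $\partial P=0$, then $\partial(\beta\wedge Z)=0$, and $\partial Z=0$ by
polarization. In particular the quadratic part of $Z$ is $FP$, for an endomorphism $F$
of $S^2\C^m$.

Define a commutative product on $\C1\oplus\C^m$ by
$$e_ae_b=\sum_d\frac{\partial Z_{ab}}{\partial\beta_d}\,e_d
+\frac{\partial Z_{ab}}{\partial\lambda}\,1.$$
The quadratic part of $\beta\wedge Z$ is a linear function of that of $P$. Comparing
coefficients, we see that this is associativity at the origin. Equivalently, the
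$2\times2$ minors of $d\Lambda$ span a space of dimension $m(m+1)/2$, a condition
independent of the symplectic frame. The argument applies at all nearby points of the
real hypersurface $\cD(\bx,\bar\bx)=0$, after a real change of frame making
$\lambda,\beta,Z$ vanish there. By holomorphy the product is associative near the
origin.

At the origin, the cyclic identity reads
$\Omega_1(u,u'u'')+\Omega_1(u',u''u)+\Omega_1(u'',uu')=0$, where $\Omega_1$ is extended
with kernel $\C1$. For an idempotent $e$ it gives $\Omega_1(u,e)=-2\Omega_1(e,eu)$.
Replacing $u$ by $eu$ shows that both sides vanish. Thus $e\in\C1$, and the algebra is
local. Multiplication by $e_a$ is traceless because $z$ is trace-free. So $\C^m$ is the
maximal ideal, and $Q=0$. The matrices $C_a=(c_{ab}^d)_{b,d}$ commute and are
nilpotent.

With summation over repeated indices, associativity gives the trace identity
$$(m-1)\partial_\lambda Z_{ab}+\partial_dZ_{ab}\,\partial_eZ_{de}
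=\partial_dZ_{ae}\,\partial_eZ_{bd}.$$
Differentiate it in $\beta_l$ at the origin and contract with $\bar c^{\,l}_{ab}$. We
obtain
\begin{equation}\label{traceF}
\tr F\bigl(2K_1-4K_2-(m-1)K_3\bigr)=0,
\end{equation}
where the Hermitian forms $K_1,K_2,K_3$ on $S^2\C^m$ take the values
$|\beta|^2|c(\beta)|^2$, $|c(\beta)\bar\beta|^2$, $|c^*(\beta\beta^T)|^2$ at
$\beta\beta^T$. By (\ref{gauss}), the Hermitian part of $F$ is $K_1-K_2+\frac14K_3$.

Put $\kappa=\sum C_a^*C_a$, $\kappa'=\sum C_aC_a^*$ and
$\chi=\tr\kappa\kappa'=\sum|C_aC_b|^2$. Since the $C_a$ commute and are nilpotent,
\begin{align*}
4\tr K_1^2&=(m+2)\tr\kappa^2+(\tr\kappa)^2,& \tr K_3^2&=\tr\kappa^2,\\
4\tr K_1K_2&=\tr\kappa^2+\chi,& \tr K_1K_3&=\chi,\\
4\tr K_2^2&=\tr\kappa'^2+2\chi,& \tr K_2K_3&=\chi.
\end{align*}
The real part of (\ref{traceF}) becomes
$$\tfrac{m-1}4\tr\kappa^2+\tfrac12(\tr\kappa)^2+\tr\kappa'^2=0.$$
Hence $c=0$, that is, $z=0$.
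\end{proof}

\section{Flatness of the boundary}

When the model is not symmetric, Proposition \ref{torsion} gives
$N_Y^{3,0}=2\ii\cT_Y(\ell,\cdot,\cdot,\cdot)$ at every point and in every gauge. Let
$L=\nabla\ell|_\cH$.

\begin{lem}\label{second}
If the model is not symmetric, each point $x_0$ has a gauge in which $\ell$, $L$,
$\sT$, $\sM$ and $R^\nabla(\cH,\cH)$ vanish at $x_0$.
\end{lem}
\begin{proof}
Choose the gauge so that $\ell=B=0$ at $x_0$; then $N=\sT=0$ there. The vertical part
of $d\varphi$ adds an arbitrary $J_W$ to $L$, so we also arrange $L\perp J_\cV$.

Let $v=Y+V$ and $W\perp Y$. By (\ref{curv}), the horizontal part of $R_vW$ has linear
term $(-\frac34J_YJ_W+\frac32a\sM_{YW})V$. This is the only contribution to the
coefficient of $a$ in $\tr R_v^2$ that is quadratic in $V$. Indeed $\dot R_Y=0$, and
$\dot R_V$ is traceless and supported on $\cH$, where $(R_0)_Y$ is scalar. The
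operators $J_YJ_W\sM_{YW}$ are symmetric, so (\ref{ledger}) gives
$\sum_iJ_{W_i}\sM_{YW_i}=0$. Writing $\sM_{YW}=[F_Y,J_W]$ and pairing with $F_Y$, we
get $\sM=0$.

By (\ref{vertical}), $R^\nabla(\cH,\cH)$ now vanishes on $\cV$. On $\cH$ it equals
$\dot R$, which has no other components. This algebraic curvature tensor is Ricci-flat,
and its holomorphic sectional curvatures vanish by Lemma \ref{holo}. For
$u,u'\in\cH^{1,0}$, the Ricci identity for $J_Y$ reads
\begin{equation}\label{ricci}
\dot R(X,X',u,u')=\cT_Y(LX,X',u,u')+\cT_Y(X,LX',u,u').
\end{equation}
Let $(X_i)$ be an orthonormal basis of $\cH$. Contracting with (\ref{Gamma}) gives, for
every $W$,
\begin{equation}\label{star}
\sum_i\dot R(X,X',X_i,J_WX_i)=2\omega_W(\Gamma LX,X')+2\omega_W(X,\Gamma LX').
\end{equation}

We show that $\dot R=0$. All these conditions on $(\dot R,L)$ are linear, and invariant
under the automorphisms $J_1,\dots,J_q$, which act by commuting involutions. We may
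thus assume that $L$ commutes with $j$ of them and anticommutes with the others. If $L$
commutes with $J_Y$, then (\ref{ricci}) shows that $\dot R$ has no $(3,1)$ part and
that its $(2,2)$ part is K\"ahler, hence zero. So $\dot R$ has type $(4,0)+(0,4)$, and
$J_Y$ can be moved from any argument to any other. For two anticommuting structures
this forces $\dot R=0$, which settles the case $j\ge2$.

Let $j\le1$, and let $J_Y$ anticommute with $L$. Write
$L\bar e_b=\sum_c\mathsf l_{bc}e_c$, so that
$\sum_i\Omega_i\mathsf l\,\Omega_i=(k-2j)\bar{\mathsf l}$. By (\ref{ricci}), the
$(2,0)$ part of the Ricci tensor of $\dot R$ is $6(k-2j)$ times the symmetric part of
$\bar{\mathsf l}$. So $L$ is skew if $j=0$. If $j=1$, apply (\ref{star}) to the
structure $J_W$ that commutes with $L$. The left side vanishes and $\Gamma$ commutes
with $L$, so $L$ is skew again.

Now compute the $(2,0)$ part of (\ref{star}) for $W=Y$, using pair symmetry and
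(\ref{ricci}). We find
$$\tfrac12(\Gamma\bar{\mathsf l}+\bar{\mathsf l}\,\Gamma)+(k-2j)\bar{\mathsf l}
=-\sum_i\tr(\mathsf l\,\Omega_i)\,\Omega_i.$$
Pair this with $\bar{\mathsf l}$. The right side gives
$\sum_i\tr(\mathsf l\,\Omega_i)^2\le0$, because $L\perp J_\cV$ makes these traces
imaginary. The left side is positive unless $L=0$, because $\Gamma+k-2j>0$. Hence
$L=0$. Then $\dot R$ is K\"ahler, and so it is zero.

Return to the original pair, for which we now know $R=R_0+O(a^{3/2})$. For a unit
$V\in\cH$, the first two identities (\ref{ledger}) show that $\tr R_V^3$ differs from
its model value by $O(a^3)$. The third then gives $R'_V=O(a^{3/2})$. By (\ref{curv}),
this means that $(\nabla_VN)_Y(V;V,\cdot)=0$. The tensor $\nabla N_Y$ is symmetric in
its first two arguments by the Ricci identity. It is skew in the last two, and its
cyclic sum in the last three is zero. Polarization therefore gives $\nabla N_Y=0$, and
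$L=0$ by (\ref{Gamma}).
\end{proof}

\begin{prop}\label{flat}
Suppose that $m\ge2$. Then $(\cH,g_\cH)$ is locally conformal to the left-invariant
structure on the nilpotent group of the model.
\end{prop}
\begin{proof}
Assume first that the model is not symmetric. At each point, use a gauge in which
$\ell$ vanishes there. The resulting complement, and the horizontal covariant
derivatives on $\cH$ and $T\cU/\cH$, do not depend on this choice. They define a
complement $\hat\cV$ and a partial connection preserving $\Omega$ and the conformal
class. Extend it to a connection with the same structure group by requiring
$\sum_i\hat R(X_i,J_YX_i)=0$ for all $Y$. Computing in the gauge of Lemma \ref{second},
we find at every point
$$\hat R(\cH,\cH)=0,\qquad \hat T(\hat\cV,\cH)=0,\qquad
\hat T(\hat\cV,\hat\cV)\subset\cH.$$

Fix a unit $Y$ and put $t_W=\hat T(Y,W)$. On $\cH$, write
$\hat R(Y,X)=\la e,X\ra I+F_X$, where $F_X$ is skew and normalizes $J_\cV$. The first
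Bianchi identity gives
$$\hat R(Y,X)X'-\hat R(Y,X')X=t_{\Omega(X,X')},$$
and the Koszul formula then expresses $F$ in terms of $e$ and $t$.

We have $\tr(\Gamma J_{Y_1}J_{Y_2}J_{Y_3})=0$ for all vertical vectors $Y_i$. Pairing
$[F_X,J_{Y_1}]J_{Y_1}$ with $\Gamma J_W$, for a unit $Y_1\perp W$, thus shows that
$F_X\perp\Gamma J_W$. In terms of $e$ and $t$, this reads
$$\bigl(2\Gamma+\tfrac12\tr\Gamma\bigr)t_W
=\Gamma J_W\Bigl(2e-\sum_{i=1}^qJ_it_i\Bigr).$$
Since $t_Y=0$, the last bracket vanishes. Hence $t=0$, $e=0$ and $F=0$. The Bianchi
identity then gives $\hat R(\hat\cV,\hat\cV)=0$. The connection is flat, with parallel
torsion $-\Omega$, and a parallel frame identifies $\cU$ locally with the group.

Assume now that the model is symmetric. If $q=7$, the structure is an octonionic
contact structure, and these are always locally flat \cite{Yam,Biq}. If $q=1$ or $3$,
then $N=S=0$. So we have an integrable CR structure, or a quaternionic contact
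structure admitting Reeb fields. Such a structure is locally flat if its conformal
curvature $\mathcal W$ vanishes (\cite{CM,Webster} for $m\ge2$, and \cite{IV}).

The tensor $\mathcal W$ is trace-free and K\"ahler for each $J_Y$. Over a point where
$B=0$, it differs from the horizontal part of $\dot R$ by terms having a factor $g_\cH$
or $\omega_W$. By Lemma \ref{holo}, the harmonic polynomial
$\mathcal W(J_YV,V,V,J_YV)$ is divisible by $|V|^2$. It therefore vanishes, and so does
$\mathcal W$.
\end{proof}

\section{Rigidity}

\begin{thm}\label{harmonic}
A complete, simply connected, noncompact harmonic manifold is flat, or homothetic to a
real hyperbolic space or a Damek--Ricci space.
\end{thm}
\begin{proof}
The result is classical up to dimension four \cite{Besse}. We may thus assume that the
curvature is not constant and that $m\ge2$, so that $h=m+q\ge3$. By Proposition
\ref{flat} there is a gauge in which $G_0$ is that of the model. The same holds for
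$G_1$ on $\ker G_0$, by the Heisenberg type condition.

Suppose that $g$ differs from the model metric. In the orthonormal frame of the model
we then have $g=I+a^pK(x)+o(a^p)$, where $p>0$ and $K\ne0$ is tangential. A tangential
derivative of $K$ costs a factor $a^{1/2}$. To leading order we may therefore freeze
$K$ at a point where it is nonzero.

The tangential and radial Einstein equations give
$$\tfrac12p(p-h)K-\tfrac12[U_0,[U_0,K]]-\tfrac p2(\tr K)U_0=\Ric',\qquad
\la U_0,K\ra=\tfrac p2\tr K.$$
Here $\Ric'$ is the variation of the Ricci tensor of the nilpotent group. Pairing with
$K$ and using (\ref{moment}), we get $p(p-h)|K|^2\ge0$. Thus $p\ge3$.

The coefficients of $a^p$ in the diagonal blocks of $R_{\partial_t}$ are
$$F_\cH=-\tfrac12p(p-1)K_{\cH\cH},\qquad F_\cV=-\tfrac12p(p-2)K_{\cV\cV}.$$
The corresponding blocks of $R'_{\partial_t}$ are $-pF_\cH$ and $-pF_\cV$, and its
mixed block is $F=\frac12(p^2-\frac14)(p-\frac32)K_{\cH\cV}$. At order $a^{2p}$, the
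identities (\ref{ledger}) give
$$p^2\bigl(|F_\cH|^2+|F_\cV|^2\bigr)+2|F|^2=4\bigl(|F_\cH|^2-|F_\cV|^2\bigr).$$
Since $p>2$, this forces $K=0$, a contradiction. So $M$ is isometric to the model on an
open set. Both manifolds are complete, simply connected and analytic, hence they are
isometric.
\end{proof}

\begin{thm}\label{main}
Let $M$ be a complete, simply connected manifold without conjugate points, of odd
dimension at least three. The following are equivalent:
\begin{enumerate}
\item the horospheres of $M$ satisfy $\tr U\equiv h$ for a constant $h$, and
$\theta(v,r)=O(e^{hr})$ for at least one vector $v\in SM$;
\item $M$ is homothetic to a real hyperbolic space or to a Damek--Ricci space.
\end{enumerate}
\end{thm}
\begin{proof}
Under the first condition, $M$ is harmonic by Theorem \ref{density}. It is not flat,
because it has a geodesic of rank one, so Theorem \ref{harmonic} gives the second
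condition. The converse follows from the explicit densities of these spaces.
\end{proof}

\small
\begin{thebibliography}{99}

\bibitem{Alek} D.V. Alekseevskii. Conjugacy of polar factorizations of Lie groups.
{\em Mat. Sb.} 84, 1971.

\bibitem{BTV} J. Berndt, F. Tricerri, L. Vanhecke. {\em Generalized Heisenberg groups
and Damek--Ricci harmonic spaces}. Lecture Notes in Math. 1598, Springer, 1995.

\bibitem{Besse} A.L. Besse. {\em Manifolds all of whose geodesics are closed}.
Springer, 1978.

\bibitem{BCG} G. Besson, G. Courtois, S. Gallot. Entropies et rigidit\'es des espaces
localement sym\'etriques de courbure strictement n\'egative. {\em Geom. Funct. Anal.}
5, 1995.

\bibitem{Biq} O. Biquard. {\em M\'etriques d'Einstein asymptotiquement sym\'etriques}.
Ast\'erisque 265, 2000.

\bibitem{BH} M.R. Bridson, A. Haefliger. {\em Metric spaces of non-positive curvature}.
Springer, 1999.

\bibitem{CS} P. Castillon, A. Sambusetti. On asymptotically harmonic manifolds of
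negative curvature. arXiv:1203.2482.

\bibitem{CM} S.S. Chern, J. Moser. Real hypersurfaces in complex manifolds. {\em Acta
Math.} 133, 1974.

\bibitem{DR} E. Damek, F. Ricci. A class of nonsymmetric harmonic Riemannian spaces.
{\em Bull. Amer. Math. Soc.} 27, 1992.

\bibitem{DY} C. Ding, Y. Yuan. On Mok's uniqueness problem of holomorphic isometries
from complex unit balls of maximal dimension into classical domains. arXiv:2610.15637.

\bibitem{FL} P. Foulon, F. Labourie. Sur les vari\'et\'es compactes asymptotiquement
harmoniques. {\em Invent. Math.} 109, 1992.

\bibitem{Heber} J. Heber. On harmonic and asymptotically harmonic homogeneous spaces.
{\em Geom. Funct. Anal.} 16, 2006.

\bibitem{Hladky} R. Hladky. Connections and curvature in sub-Riemannian geometry.
{\em Houston J. Math.} 38, 2012.

\bibitem{IV} S. Ivanov, D. Vassilev. Conformal quaternionic contact curvature and the
local sphere theorem. {\em J. Math. Pures Appl.} 93, 2010.

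\bibitem{KNP} J. Kim, P.-A. Nagy, J.H. Park. Higher order obstructions to Riccati-type
equations. arXiv:2407.16915.

\bibitem{KP} G. Knieper, N. Peyerimhoff. Geometric properties of rank one
asymptotically harmonic manifolds. {\em J. Differential Geom.} 100, 2015.

\bibitem{Lauret} J. Lauret. Ricci soliton homogeneous nilmanifolds. {\em Math. Ann.}
319, 2001.

\bibitem{Led} F. Ledrappier. Harmonic measures and Bowen--Margulis measures. {\em
Israel J. Math.} 71, 1990.

\bibitem{Mok} N. Mok. Holomorphic isometries of the complex unit ball into irreducible
bounded symmetric domains. {\em Proc. Amer. Math. Soc.} 144, 2016.

\bibitem{Nik} Y. Nikolayevsky. Two theorems on harmonic manifolds. {\em Comment. Math.
Helv.} 80, 2005.

\bibitem{SS} V. Schroeder, H. Shah. On 3-dimensional asymptotically harmonic manifolds.
{\em Arch. Math.} 90, 2008.

\bibitem{Szabo} Z.I. Szab\'o. The Lichnerowicz conjecture on harmonic manifolds. {\em
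J. Differential Geom.} 31, 1990.

\bibitem{Webster} S. Webster. Pseudo-Hermitian structures on a real hypersurface. {\em
J. Differential Geom.} 13, 1978.

\bibitem{Yam} K. Yamaguchi. Differential systems associated with simple graded Lie
algebras. {\em Adv. Stud. Pure Math.} 22, 1993.

\bibitem{Zimmer} A. Zimmer. Compact asymptotically harmonic manifolds. arXiv:1205.2271.

\end{thebibliography}

\end{document}
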